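\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\h{\mathfrak h}\def\m{\mathfrak m}
\def\OO{\mathcal O}\def\UU{\mathcal U}\def\LL{\mathcal L}\def\GG{\mathcal G}
\def\wt{{\rm wt}}\def\hgt{{\rm ht}}\def\ad{{\rm ad}}\def\Mod{{\rm Mod}}

\title{Ordering Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group is left-orderable and that every pure Artin group is bi-orderable. No assumption is made on the Coxeter matrix. The left-order can be chosen to share three features of the Dehornoy order: the $s_i$-positive elements are positive, the conjugates of the standard generators are positive, and the Artin monoid is well-ordered. The proof rests on a faithful action of the Artin group on a polynomial ring built from a Kac--Moody algebra.
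\end{abstract}

\maketitle

\section{Introduction}

A \emph{left-order} on a group $G$ is a total order such that $g<h$ implies $fg<fh$. It is a \emph{bi-order} if $g<h$ also implies $gf<hf$. A left-order is encoded by its \emph{positive cone} $P=\{g\mid g>1\}$, which can be any subset such that $PP\subset P$ and $G=P\sqcup P^{-1}\sqcup\{1\}$.

Suppose that $G$ is generated by $s_1,\dots,s_n$. An element is \emph{$s_i$-positive} if it is represented by a word in $s_i,s_{i+1}^{\pm1},\dots,s_n^{\pm1}$ in which $s_i$ occurs. The model for the results of this paper is the following.

\begin{thm}[Dehornoy \cite{Deh}, Laver \cite{Lav}]\label{thm1_1}
In the braid group with its standard generators, the elements that are $s_i$-positive for some $i$ form the positive cone of a left-order. For this order the conjugates of the generators are positive and the positive braid monoid is well-ordered.
\end{thm}

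Dehornoy--Dynnikov--Rolfsen--Wiest \cite{DDRW} ask which Artin groups are left-orderable. Those of types $B_n$, $\tilde A_n$ and $D_n$ are, because they embed in braid groups or in mapping class groups of surfaces with boundary (see Paris \cite{Par2}). This method does not reach the types $E_6$, $E_7$, $E_8$, by Wajnryb \cite{Waj}, and in general $s_i$-positivity alone does not define a total order, by Sibert \cite{Sib}.

Another approach is due to Arcis--Paris \cite{ArPa}. They show that two conditions on the alternating forms of a Garside group, Condition A and Condition B, yield a Dehornoy structure, and that iterating such structures yields left-orders. They check these conditions in types $A_n$ and $I_2(m)$. Recently Fromentin--Godelle \cite{FrGo} showed that, in spherical type, Condition A nearly always holds while Condition B seldom does. To our knowledge, left-orderability has remained open even in types $E_6$, $E_7$ and $E_8$.

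Our goal is to answer the question for all Artin groups, spherical or not.

\begin{thm}\label{thm1_2}
Let $A$ be an Artin group and let $s_1,\dots,s_n$ be its standard generators, listed in any order.
\begin{itemize}
\item[(1)] For each $\epsilon\in\{\pm1\}^n$ there is a left-order on $A$ such that $g^{\epsilon_i}>1$ for all $i$ and all $s_i$-positive $g$.
\item[(2)] For $\epsilon=(1,\dots,1)$ this order can be chosen so that all conjugates of $s_1,\dots,s_n$ are positive and the Artin monoid is well-ordered.
\end{itemize}
\end{thm}

\begin{thm}\label{thm1_3}
Every pure Artin group is bi-orderable.
\end{thm}

For the braid group with its usual numbering, the order in Theorem \ref{thm1_2}\,(2) is the Dehornoy order, since its positive cone contains that of Theorem \ref{thm1_1}. As for any left-orderable group, it follows from Theorem \ref{thm1_2} that the group algebra of an Artin group over a field has no zero divisors and only trivial units. In spherical type Theorem \ref{thm1_3} is due to Marin \cite{Mar}. We do not claim that our orders come from Dehornoy structures in the sense of \cite{ArPa}: the convex subgroups that we construct contain the parabolic subgroups $\langle s_{i+1},\dots,s_n\rangle$, but may be larger.

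In Section \ref{Sec2} we collect the known results that we use. In Section \ref{Sec3} we give conditions under which a path in the Cayley graph of $A$ can be pushed into a smaller subset (see Theorem \ref{thm3_1}). The strategy of lowering paths through spherical cosets, one layer at a time, comes from the preprints of OpenAI \cite{OAI1,OAI2}. These use harmonic heights for a categorical action to prove the $K(\pi,1)$ conjecture (hence torsion-freeness) and to solve the word problem. Our height is the minimum of a convex function, and we use none of their results.

In Section \ref{Sec4} we define an action of $A$ on a polynomial ring and deduce from Theorem \ref{thm3_1} that it is faithful (see Theorem \ref{thm4_1}). This action is modelled on the braid symmetries of bosonic extensions of Kashiwara--Kim--Oh--Park \cite{KKOP1}, which they proved faithful in finite type \cite{KKOP2}; see also Fraser \cite{Fra}. In Section \ref{Sec5} we expand the action at the origin and prove Theorem \ref{thm1_3}. In Section \ref{Sec6} we pass from the pure Artin group to $A$, by comparing two specializations of a Burau representation, and prove Theorem \ref{thm1_2}. A reader interested only in spherical type may replace Sections \ref{Sec3} to \ref{Sec5} with Marin's theorem.

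\section{Preliminaries}\label{Sec2}

We fix a Coxeter matrix $(m_{s,t})$ over a finite set $S$. The \emph{Artin group} $A$ is generated by $S$, subject to the relations $sts\cdots=tst\cdots$ with $m_{s,t}$ letters on each side, for $s\ne t$ and $m_{s,t}\neq\infty$. The \emph{Artin monoid} $A^+$ has the same presentation. Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W$, and the kernel $PA$ of $A\to W$ is the \emph{pure Artin group}.

We write $\ell$ for the length in $W$, and $[w]\in A^+$ for the element represented by the reduced expressions of $w\in W$. Note that $[sw]=s^{\pm1}[w]$. For $T\subset S$ we denote by $A_T$, $A_T^+$, $W_T$ the subgroups or submonoid generated by $T$. We call $T$ \emph{spherical} if $W_T$ is finite. In that case $w_T$ is the longest element of $W_T$ and $\Delta_T=[w_T]$. Divisibility is always taken in $A^+$.

\begin{thm}[Paris \cite{Par1}, Brieskorn--Saito \cite{BrSa}, Deligne \cite{Del}]\label{thm2_1}
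\leavevmode
\begin{itemize}
\item[(1)] The map $A^+\to A$ is injective.
\item[(2)] If $T$ is spherical, each element of $A_T$ has the form $a^{-1}b$ with $a,b\in A_T^+$. It also has the form $cd^{-1}$, where $c,d\in A_T^+$ have no common right divisor in $S$.
\end{itemize}
\end{thm}

Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and symmetric form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{s,t})$. Let $V^+$ be the cone of vectors with nonnegative coordinates, and let $V_T$ be the span of the $\alpha_t$, $t\in T$. Set $\alpha_s^\vee=(\alpha_s,\cdot)\in V^*$. The group $W$ acts on $V$ and $V^*$ by $s\beta=\beta-(\alpha_s,\beta)\alpha_s$ and $sy=y-y(\alpha_s)\alpha_s^\vee$. We set
\[
C=\{y\in V^*\mid y(\alpha_s)\ge0\text{ for all }s\},\qquad T(y)=\{s\in S\mid y(\alpha_s)=0\}.
\]

\begin{thm}[see Bourbaki \cite{Bou}]\label{thm2_2}
\leavevmode
\begin{itemize}
\item[(1)] $W$ acts faithfully on $V$, and $T$ is spherical if and only if the form is positive definite on $V_T$.
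\item[(2)] We have $w\alpha_s\in V^+$ if $\ell(ws)>\ell(w)$, and $w\alpha_s\in-V^+$ otherwise.
\item[(3)] If $w\in W_T$ and $y,wy\in C$, then $wy=y$ and $w\in W_{T\cap T(y)}$.
\item[(4)] If $T$ is spherical, each $W_T$-orbit in $V^*$ contains some $y$ with $y(\alpha_t)\ge0$ for all $t\in T$. Moreover $w_T^2=1$ and $w_T(V_T\cap V^+)\subset-V^+$.
\end{itemize}
\end{thm}

Next we unfold the Coxeter matrix into a graph $\Gamma$ without labels, as in Crisp \cite{Cri}, Paris \cite{Par1} and Heng--Licata \cite{HeLi}. Let $E$ be the set of pairs $e=\{s,t\}$ with $m=m_{s,t}\ge3$. If $m$ is finite, let $\Gamma_e$ be the path with vertices $1,\dots,m-1$ and set $d_e(a)=\sin(a\pi/m)$. If $m=\infty$, let $\Gamma_e$ be a triangle and set $d_e(a)=1$. In both cases the sum of $d_e$ over the neighbours of a vertex $a$ is $2\cos(\pi/m)\,d_e(a)$.

The vertex set of $\Gamma$ is $I=\bigsqcup_sI_s$, where $I_s=\{s\}\times\prod_{e\in E}\Gamma_e$. Two vertices $(s,a)$ and $(t,b)$ are adjacent if $e=\{s,t\}\in E$, the vertices $a_e$ and $b_e$ are adjacent in $\Gamma_e$, and $a_{e'}=b_{e'}$ for all $e'\ne e$. Let $\tilde A$ be the Artin group with generators $\sigma_i$, $i\in I$, and with label $3$ for adjacent vertices and $2$ otherwise.

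There is no edge inside $I_s$. If $s\neq t$ and $m=m_{s,t}$ is finite, each component of the subgraph on $I_s\cup I_t$ is a path with $m-1$ vertices. In the braid group on $m$ strands, let $x$ and $y$ be the products of the odd and of the even generators. Then both alternating products of $m$ factors $x,y$ equal the half twist (see \cite{Cri}). So we have a homomorphism
\[
\varphi:A\to\tilde A,\qquad s\mapsto\prod_{i\in I_s}\sigma_i.
\]
Through $\varphi$ and the Coxeter group of $\Gamma$, the group $A$ acts on the root lattice $\Z^I$ of $\Gamma$, whose simple roots we denote by $\varepsilon_i$. Each $s^2$ acts trivially, so this is an action of $W$. Define the \emph{weight} map $\wt:\Z^I\to V$ by $\wt(\varepsilon_i)=\prod_ed_e(a_e)\,\alpha_s$ for $i=(s,a)$. The above property of $d_e$ says that $\wt$ is $W$-equivariant. Its image spans $V$.

Let $\g=\bigoplus_{\gamma\in\Z^I}\g_\gamma$ be the Kac--Moody algebra of $\Gamma$ over $\Q$, with Chevalley generators $e_i,e_i^-$. Let $\omega$ be the Chevalley involution, which exchanges $e_i$ and $-e_i^-$. A \emph{root vector} is an element of some $\g_\gamma$ with $\gamma\neq0$, and its \emph{weight} is $\wt(\gamma)$.

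\begin{thm}[see Kac \cite{Kac}, Kac--Peterson \cite{KaPe}]\label{thm2_3}
\leavevmode
\begin{itemize}
\item[(1)] Each $\g_\gamma$ is finite dimensional, and is zero unless $\pm\gamma\in\N^I$. The subalgebra $\n=\bigoplus_{\gamma\in\N^I\setminus\{0\}}\g_\gamma$ is generated by the $e_i$.
\item[(2)] The maps $\ad\,e_i$ and $\ad\,e_i^-$ are locally nilpotent. The automorphisms $r_i=\exp(\ad\,e_i)\exp(-\ad\,e_i^-)\exp(\ad\,e_i)$ satisfy the relations of $\tilde A$ and commute with $\omega$.
\item[(3)] The map $r_i$ sends $\g_\gamma$ onto $\g_{\gamma-(\gamma,\varepsilon_i)\varepsilon_i}$ and exchanges $e_i$ and $-e_i^-$. Its square acts on $\g_\gamma$ by $(-1)^{(\gamma,\varepsilon_i)}$.
\end{itemize}
\end{thm}

So $A$ acts on $\g$ via $\varphi$. For $w\in W$ we denote by $r_w$ the action of $[w]$. It sends $\g_\gamma$ onto $\g_{w\gamma}$.

Let $\Sigma$ be a compact oriented surface each of whose components has nonempty boundary, and let $\Mod(\Sigma)$ be its mapping class group relative to $\partial\Sigma$. By an \emph{arc} we mean a properly embedded oriented arc, up to isotopy fixing its endpoints.

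\begin{thm}[Rourke--Wiest \cite{RoWi}, Short--Wiest \cite{ShWi}, Honda--Kazez--Mati\'c \cite{HKM}]\label{thm2_4}
The arcs starting at a given point carry a total order, invariant under $\Mod(\Sigma)$, such that $t(a)\ge a$ for each arc $a$ and each right-handed Dehn twist $t$. There is a finite family of arcs such that only the identity of $\Mod(\Sigma)$ fixes all of them.
\end{thm}

We also need two forms of Higman's lemma.

\begin{thm}[Higman \cite{Hig}]\label{thm2_5}
\leavevmode
\begin{itemize}
\item[(1)] In any infinite sequence of words over $S$, some term is a (not necessarily consecutive) subword of a later term.
\item[(2)] For any infinite sequence $D_1,D_2,\dots$ of finite subsets of $\N^I$ there exist $i<j$ such that each element of $D_i$ is coordinatewise at most some element of $D_j$.
\end{itemize}
\end{thm}

Finally, let $G=G_0\supset G_1\supset\cdots$ be a finite or infinite chain of subgroups with trivial intersection. Suppose given subsets $Q_j$ such that
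\begin{equation}\label{eq2_1}
Q_jQ_j\subset Q_j,\qquad G_jQ_jG_j\subset Q_j,\qquad G_{j-1}=Q_j\sqcup Q_j^{-1}\sqcup G_j.
\end{equation}
Then $\bigsqcup_jQ_j^{\epsilon_j}$ is a positive cone for every choice of signs $\epsilon_j$, as in \cite[Proposition 3.1]{ArPa}. Such subsets exist in particular if each $G_j$ is normal in $G_{j-1}$ with left-orderable quotient.

\section{Paths in Artin groups}\label{Sec3}

A \emph{path} is a finite sequence $g_0,\dots,g_n$ in $A$ such that $g_ig_{i-1}^{-1}\in S\cup S^{-1}$ for all $i$.

\begin{defin}
A subset $Y$ of $A$ is \emph{saturated} if:
\begin{itemize}
\item[(Y1)] $A^+Y\subset Y$;
\item[(Y2)] whenever $T$ is spherical and $g,g'\in Y$ satisfy $g'\in A_Tg$, there is $h\in Y$ such that $g,g'\in A_T^+h$.
\end{itemize}
\end{defin}

\begin{defin}
A \emph{support function} on a saturated set $Y$ assigns to each $g\in Y$ a finite subset $D(g)$ of $\wt(\N^I\setminus\{0\})$ so that, for all $g\in Y$, $s\in S$ and $T\subset S$:
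\begin{itemize}
\item[(D1)] $D(sg)\subset D(g)+\R\alpha_s$;
\item[(D2)] if $\beta\in D(g)\setminus\R\alpha_s$, then $s\beta\in D(sg)$;
\item[(D3)] if $s\in T$ and $x\in A_T^+$, then $D(xs^2g)$ contains $D(xsg)$ and $D(xg)\setminus V_T$;
\item[(D4)] if $T$ is spherical and $D(g)\subset V_T$, then $D(\Delta_Tg)=\emptyset$.
\end{itemize}
We set $Y'=\{g\in Y\mid D(g)=\emptyset\}$. By (D1) we have $A^+Y'\subset Y'$.
\end{defin}

\begin{thm}\label{thm3_1}
Let $D$ be a support function on a saturated set $Y$. If two elements of $Y'$ are joined by a path in $Y$, then they are joined by a path in $Y'$.
\end{thm}

We fix $Y$ and $D$ for the rest of the section. Let $\rho\in V^*$ take the value $1$ on each $\alpha_s$. Set $Q=\rho-\sum_s\R_{\ge0}\alpha_s^\vee$ and $K=C\cap Q$. This is a nonempty closed convex polyhedron. For $g\in Y$ and $y\in C$ we set
\[
F_g(y)=\max\{y(\beta)\mid\beta\in D(g)\cup\{0\}\}.
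\]
The function $F_g$ is convex, piecewise linear and nonnegative, hence it has a minimum on $K$. We call this minimum the \emph{height} of $g$ and denote it by $\hgt(g)$.

\begin{lem}\label{lem3_2}
\leavevmode
\begin{itemize}
\item[(1)] If $y\in K$, then $T(y)$ is spherical.
\item[(2)] If $T$ is spherical, then $W_TC$ and $W_TK$ are convex, and each $z\in C$ with $T(z)=T$ is interior to $W_TC$.
\item[(3)] The set $\hgt(Y)\subset\R$ is well-ordered.
\end{itemize}
\end{lem}

\begin{proof}
{\it Part (1):} Write $y=\rho-\sum_sx_s\alpha_s^\vee$ with $x_s\ge0$. Set $T=T(y)$ and $v=\sum_{s\in T}x_s\alpha_s$. For $t\in T$ we have $(v,\alpha_t)\ge\sum_{s\in S}x_s(\alpha_s,\alpha_t)=1$, hence $x_t>0$. So each $\beta\in V_T$ can be written $\beta=\sum_{t\in T}c_tx_t\alpha_t$, and
\[
(\beta,\beta)=\sum_{t\in T}c_t^2x_t(v,\alpha_t)-\sum_{\{s,t\}\subset T}(\alpha_s,\alpha_t)\,x_sx_t(c_s-c_t)^2.
\]
This is positive if $\beta\ne0$, so $T$ is spherical.

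{\it Part (2):} By Theorem \ref{thm2_2}\,(2) and (4), $W_TC$ is defined by the inequalities $y(w\alpha_s)\ge0$ for $w\in W_T$ and $s\notin T$. These are strict at $z$. For $y\in C$ and $w\in W$, induction on $\ell(w)$ and Theorem \ref{thm2_2}\,(2) give $wy\in y-\sum_s\R_{\ge0}\alpha_s^\vee$. Hence $WK\subset Q$, and $W_TK=W_TC\cap\bigcap_{w\in W_T}wQ$ is convex.

{\it Part (3):} Let $g_1,g_2,\dots$ be a sequence in $Y$. Lift each $D(g_i)$ to a finite subset of $\N^I$. Theorem \ref{thm2_5}\,(2) gives $i<j$ such that $F_{g_i}\le F_{g_j}$ on $C$. So the heights cannot be strictly decreasing.
\end{proof}

By (D1) and (D2), the sets $D(g)\cup\{0\}$ and $D(sg)\cup\{0\}$ have the same image in $V/\R\alpha_s$. Thus
\begin{equation}\label{eq3_1}
F_{sg}(y)=F_g(y)\quad\text{if }s\in T(y).
\end{equation}
A \emph{point} is a pair $(g,y)\in Y\times K$, where $(g,y)$ and $(g',y)$ are regarded as equal when $g'\in A_{T(y)}g$. By (Y2) and \eqref{eq3_1}, $F_g(y)$ depends only on the point.

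Let $T$ be spherical and let $h\in Y$. We define $\Phi_h:W_TC\to\R$ by
\[
\Phi_h(w^{-1}y)=F_{[w]h}(y)\qquad(w\in W_T,\ y\in C).
\]
For $p=w^{-1}y\in W_TK$ we denote by $\langle h,p\rangle$ the point $([w]h,y)$. Both are well defined by Theorem \ref{thm2_2}\,(3), the equality $[tw]=t^{\pm1}[w]$, and \eqref{eq3_1}. The set $T$ will be clear from the context.

\begin{lem}\label{lem3_3}
The function $\Phi_h$ is convex.
\end{lem}

\begin{proof}
The function is continuous. By density, it suffices to prove convexity along segments that pass from one cone $w^{-1}C$ to another only through a common facet. So it suffices to prove convexity on $w^{-1}C\cup(sw)^{-1}C$ when $s\in T$ and $\ell(sw)>\ell(w)$. Set $g=[w]h$ and translate by $w$. We are reduced to the function on $C\cup sC$ equal to $F_g(y)$ on $C$ and to $F_{sg}(sy)$ on $sC$.

Let $L$ be a line parallel to $\alpha_s$ that meets $D(g)\cup\{0\}$. Let $\beta_L$ and $\gamma_L$ be the elements of $D(g)\cup\{0\}$ and of $D(sg)\cup\{0\}$ on $L$ with the largest coordinate on $\alpha_s$. We have $\gamma_L-s\beta_L\in\R_{\ge0}\alpha_s$. This is obvious if $L=\R\alpha_s$, and follows from (D2) otherwise. Applying $s$ gives $\beta_L-s\gamma_L\in\R_{\ge0}\alpha_s$. So $y(\beta_L)\ge y(s\gamma_L)$ on $C$, and the opposite inequality holds on $sC$. Hence our function is $\max_L\max\{y(\beta_L),y(s\gamma_L)\}$, which is convex.
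\end{proof}

\begin{lem}\label{lem3_4}
Let $T$ be spherical, $h\in Y$, $s\in T$ and $p\in W_TC$.
\begin{itemize}
\item[(1)] If $p(\alpha_s)\ge0$, then $\Phi_{sh}(p)=\Phi_h(sp)$. If moreover $p\in W_TK$, then $\langle sh,p\rangle=\langle h,sp\rangle$.
\item[(2)] If $p(\alpha_s)\le0$, then $\Phi_{sh}(sp)\le\Phi_{sh}(p)$.
\item[(3)] Let $z\in C$ satisfy $T(z)=T$ and $F_h(z)>0$. If $p$ is close enough to $z$, then $\Phi_h(sp)\le\Phi_{sh}(p)$.
\end{itemize}
\end{lem}

\begin{proof}
If $p(\alpha_s)\ge0$, we can write $p=w^{-1}y$ with $y\in C$ and $\ell(ws)>\ell(w)$. Indeed, this holds automatically if $p(\alpha_s)>0$, and we may replace $w$ with $ws$ if $p(\alpha_s)=0$. Then $[w]s=[ws]$ and $sp=(ws)^{-1}y$, which gives Part (1).

If $p(\alpha_s)\le0$, we write $sp=w^{-1}y$ in the same way. Then
\[
\Phi_{sh}(p)=F_{[w]s^2h}(y),\qquad\Phi_{sh}(sp)=F_{[w]sh}(y),\qquad\Phi_h(sp)=F_{[w]h}(y).
\]
Part (2) follows from (D3). In Part (3), $y$ is close to $z$, the form $z$ vanishes on $V_T$, and $F_{[w]h}(z)=F_h(z)>0$. So the maximum defining $F_{[w]h}(y)$ is attained outside $V_T$, and (D3) applies again. The case $p(\alpha_s)\ge0$ of Part (3) is contained in Part (1).
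\end{proof}

For the next two lemmas we fix $\lambda>0$. An element $g\in Y$ is \emph{low} if $\hgt(g)<\lambda$. A path is \emph{low} if all its terms are. A point $(g,y)$ is \emph{good} if $A_{T(y)}g$ contains a low element.

\begin{lem}\label{lem3_5}
Let $T$ be spherical.
\begin{itemize}
\item[(1)] Let $h\in Y$ and $x\in A_T^+$. If $xh$ is low, then a low path joins it to $[w]h$ for some $w\in W_T$.
\item[(2)] Any two low elements of a coset $A_Tg$ are joined by a low path.
\end{itemize}
\end{lem}

\begin{proof}
We first show that two low elements $[w]h$ and $[w']h$, with $h\in Y$ and $w,w'\in W_T$, are joined by a low path. By Lemmas \ref{lem3_2} and \ref{lem3_3} there is a segment in $W_TK$ from $w^{-1}K$ to $w'^{-1}K$ on which $\Phi_h<\lambda$. Let $X$ be the set of $v\in W_T$ such that $v^{-1}K$ meets this segment. Then $[v]h$ is low for all $v\in X$. The elements $v$ such that $v^{-1}K$ contains a given $p$ form a coset $W_{T'}v$. The segment is connected and the sets $v^{-1}K$ are closed. So any two elements of $X$ are joined within $X$ by left multiplications by elements of $T$. This gives the required path.

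We prove Part (1) by induction on the length of $x$. Suppose that $x$ is not of the form $[w]$. Taking the longest reduced prefix of a word for $x$, we get $x=[w]s^2x'$ with $\ell(ws)>\ell(w)$. Set $h'=sx'h$. By (D3), $[w]h'$ is low. By the first paragraph a low path joins it to $xh=[ws]h'$. Now apply the inductive hypothesis to $[w]sx'$.

Part (2) follows from (Y2), Part (1) and the first paragraph.
\end{proof}

The next lemma is what allows us to lower a stretch of a path along which the height is constant.

\begin{lem}\label{lem3_6}
Let $g\in Y$ and $y,z\in K$ be such that $F_g(y)\le\lambda$ and $F_g(z)\le\lambda$. If $(g,z)$ is good, then $(g,y)$ is good.
\end{lem}

\begin{proof}
We argue by induction on the cardinality of $T=T(z)$. By (Y2) there is $h\in Y$ such that $A_T^+h$ contains $g$ and a low element. By Lemma \ref{lem3_5}\,(1), $\Phi_h$ takes a value less than $\lambda$ on $W_TK$. Note that $\Phi_{xh}(z)=F_g(z)\le\lambda$ for all $x\in A_T^+$. We prove the following by a second induction, on the length of $x\in A_T^+$:
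\begin{center}
if $p\in W_TK$ and $\Phi_{xh}(p)\le\lambda$, then $\langle xh,p\rangle$ is good.
\end{center}
The lemma is the case $xh=g$, $p=y$. For brevity we say that $p$ is good when $\langle xh,p\rangle$ is.

Suppose that $\Phi_{xh}(q)<\lambda$ for some $q\in W_TK$. Then $\Phi_{xh}<\lambda$ on $(p,q]$. Some $w^{-1}K$ contains both $p$ and an element of $(p,q]$, so $[w]xh$ is low and $p$ is good. This covers the case $x=1$. From now on we assume that $\Phi_{xh}\ge\lambda$ on $W_TK$. Then
\[
Z=\{q\in W_TK\mid\Phi_{xh}(q)=\lambda\}
\]
is convex and contains $p$ and $z$.

{\it Step 1: localization.}
If $p=w^{-1}y_0$ with $y_0\in K$, each element of the open segment $(z,p)$ has the form $w^{-1}y_1$ with $y_1\in K$ and $T(y_1)\subset T(y_0)$. If such an element is good, so is $p$. Thus we may move $p$ towards $z$ as far as we wish.

Let $B$ be a $W_T$-invariant open ball centred at $z$, so small that $T(y_1)\subset T$ for all $y_1\in K\cap B$. We assume that $p\in B$. We call an element of $Z\cap B$ \emph{central} if it is fixed by $W_T$, that is, if it vanishes on $V_T$. Central elements are good, because $xh\in A_Tg$. A non-central element has the form $w^{-1}y_1$ with $T(y_1)\subsetneq T$. Applying the first inductive hypothesis in each of the sets $w^{-1}K$, we obtain:
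\begin{itemize}
\item[$(*)$] if a segment in $Z\cap B$ has no central element and has a good element, then all its elements are good.
\end{itemize}

{\it Step 2: reduction to a coroot direction.}
By Lemma \ref{lem3_4}\,(1) and the second inductive hypothesis:
\begin{itemize}
\item[$(**)$] if $t\in T$ left divides $x$, then each $q\in Z$ with $q(\alpha_t)\ge0$ is good.
\end{itemize}
Choose $s\in T$ that left divides $x$. We may assume that $p(\alpha_s)<0$. By Lemma \ref{lem3_4}\,(2), $q=sp$ lies in $Z$, and it is good by $(**)$. By $(*)$ we are done unless $[p,q]$ has a central element. Such an element is fixed by $s$, so it is the midpoint. It lies in $K\cap Z\cap B$ and vanishes on $\alpha_t$ exactly for $t\in T$. These are the only properties of $z$ used below, so we rename it $z$. Now
\[
p=z-c\alpha_s^\vee,\qquad q=z+c\alpha_s^\vee,\qquad c>0,
\]
and, as in Step 1, we may take $c$ as small as we wish.

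{\it Step 3: removing the powers of $s$.}
Write $x=sx'$. Near $z$, the convex piecewise linear function $\Phi_{xh}$ is the maximum of finitely many linear forms that take the value $\lambda$ at $z$. These forms are at most $\lambda$ at $p$ and $q$, so they vanish on $\alpha_s^\vee$. Hence, near $z$, $\Phi_{xh}$ is constant on the lines parallel to $\alpha_s^\vee$.

By Lemma \ref{lem3_4}\,(3) we have $\Phi_{x'h}(z\pm c\alpha_s^\vee)\le\lambda$ for small $c$, so the same conclusion holds for $\Phi_{x'h}$. By Lemma \ref{lem3_4}\,(1) the two functions agree on the hyperplane fixed by $s$. Thus they agree near $z$. Write $x=s^nx''$, where $s$ does not left divide $x''$. Repeating the argument, we get $\Phi_{xh}=\Phi_{x''h}$ near $z$.

{\it Step 4: conclusion.}
By convexity, $\Phi_h$ takes values less than $\lambda$ at elements of $W_TK$ arbitrarily close to $z$. So $x''\ne1$, and some $t\in T\setminus\{s\}$ left divides $x''$.

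If $m_{s,t}=2$, then $t$ left divides $x$ and $p(\alpha_t)=0$, hence $p$ is good by $(**)$.

If $m_{s,t}\ge3$, then $q(\alpha_t)<0$. By Lemma \ref{lem3_4}\,(2), $\Phi_{x''h}(tq)\le\Phi_{x''h}(q)$. So, for small $c$, Step 3 gives $tq\in Z\cap B$. The restrictions of $q$ and $tq$ to $V_T$ are those of $c\alpha_s^\vee$ and $c\alpha_s^\vee-c(\alpha_s,\alpha_t)\alpha_t^\vee$. They are linearly independent, since the form is definite on $V_T$. The restriction of $p$ is opposite to that of $q$. Hence neither $[q,tq]$ nor $[tq,p]$ has a central element. Since $q$ is good, $(*)$ shows that $p$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3_1}]
Take two distinct elements of $Y'$ joined by a path in $Y$. By Lemma \ref{lem3_2}\,(3) we can choose such a path $g_0,\dots,g_n$ for which $\lambda=\max_i\hgt(g_i)$ is minimal.

Let $1\le i\le n$ and write $\{g_{i-1},g_i\}=\{h,sh\}$. For $T=\{s\}$, the function $\Phi_h$ is at most $\lambda$ at some element of $K$ and at some element of $sK$. By convexity there is $y_i\in K$ with $s\in T(y_i)$ and $F_h(y_i)\le\lambda$. So $(g_{i-1},y_i)$ and $(g_i,y_i)$ are the same point. For $1\le i\le n-1$ let $z_i$ be the midpoint of $[y_i,y_{i+1}]$. Then $F_{g_i}(z_i)\le\lambda$ and $T(z_i)=T(y_i)\cap T(y_{i+1})$.

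Set $g_0'=g_0$ and $g_n'=g_n$. For any choice of elements $g_i'\in A_{T(z_i)}g_i$, $1\le i\le n-1$, the elements $g_{i-1}'$ and $g_i'$ lie in the same coset $A_{T(y_i)}g_i$, and $T(y_i)$ is spherical.

Suppose that $\lambda>0$. Since $g_0$ is low, $(g_0,y_1)$ is good. Applying Lemma \ref{lem3_6} successively to $g_1,\dots,g_{n-1}$, we see that all the points $(g_i,y_i)$ and $(g_i,z_i)$ are good. So we can choose each $g_i'$ low. Then Lemma \ref{lem3_5}\,(2) gives a low path from $g_0$ to $g_n$, which contradicts the minimality of $\lambda$.

So $\lambda=0$. The equality $F_{g_i}(z_i)=0$ means that $D(g_i)\subset V_{T(z_i)}$. By (D4) we can choose $g_i'=\Delta_{T(z_i)}g_i\in Y'$. By Theorem \ref{thm2_1}\,(2) there exist $a,b\in A^+$ such that $ag_i'=bg_{i-1}'$. Since $A^+Y'\subset Y'$, this gives a path in $Y'$ from $g_{i-1}'$ to $g_i'$.
\end{proof}

\section{The polynomial action}\label{Sec4}

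Let $U$ be the set $\prod_{\gamma\in\N^I\setminus\{0\}}\g_\gamma$ with the group law given by the Baker--Campbell--Hausdorff formula. We write $\exp(\xi)$ for $\xi$ viewed as an element of $U$. Fix a basis $\mathcal B$ of $\n$ made of root vectors and containing the $e_i$. It gives coordinates $x_b$, $b\in\mathcal B$, on $U$, and each coordinate of a product is a polynomial in finitely many coordinates of the factors.

A subspace of $\n$ is \emph{graded} if it is spanned by root vectors. Each graded subalgebra defines a subgroup of $U$. If $\n$ is the direct sum of two graded subalgebras, then each $u\in U$ factors uniquely as a product of elements of the two subgroups, in either prescribed order, and the factors depend polynomially on $u$. This is seen by induction on the sum of the coordinates of $\gamma$.

For $w\in W$, let $\n_w$ (resp. $\n^w$) be spanned by the root vectors of $\n$ whose weight $\beta$ satisfies $w\beta\in-V^+$ (resp. $w\beta\in V^+$). These are complementary graded subalgebras, and we denote by $U_w$ and $U^w$ the corresponding subgroups. We have isomorphisms $r_w:U^w\to U^{w^{-1}}$ and $\omega r_w:U_w\to U_{w^{-1}}$. For $s\in S$, the algebra $\n_s$ is abelian with basis $(e_i)_{i\in I_s}$, the algebra $\n^s$ is an ideal of $\n$, and $\omega r_s$ is the identity on $U_s$.

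We define a bijection $\tau_w$ of $U^\Z$ as follows. Let $u=(u_k)_{k\in\Z}$ and write $u_k=a_kb_k$ with $a_k\in U_w$ and $b_k\in U^w$. Then
\begin{equation}\label{eq4_1}
\tau_w(u)_k=r_w(b_k)\cdot\omega r_w(a_{k+1}).
\end{equation}
Both $\tau_w$ and its inverse are polynomial.

Let $\OO=\Q[x_{b,k}\mid b\in\mathcal B,\ k\in\Z]$ be the ring of polynomial functions on $U^\Z$, where $x_{b,k}(u)=x_b(u_k)$. Let $\OO_k$ be the subring of functions that depend only on the $u_j$ with $j\ge k$. Set $f_0=\sum_{i\in I}x_{e_i,0}$. The main result of this section is the following.

\begin{thm}\label{thm4_1}
The formula $s\cdot f=f\circ\tau_s$ defines an action of $A$ on $\OO$. For $g\in A$ we have $g\cdot f_0\in\OO_0$ if and only if $g\in A^+$. In particular, the action is faithful.
\end{thm}

\begin{lem}\label{lem4_2}
If $\ell(sw)>\ell(w)$, then $\tau_{sw}=\tau_s\circ\tau_w$.
\end{lem}

\begin{proof}
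Since $w^{-1}\alpha_s\in V^+$, we have $U_s\subset U^{w^{-1}}$, $U_{w^{-1}}\subset U^s$ and $U_w\subset U_{sw}$. With the notation of \eqref{eq4_1}, write $r_w(b_k)=c_kd_k$ with $c_k\in U_s$ and $d_k\in U^s\cap U^{w^{-1}}$. Then $u_k$ is the product of $a_kr_w^{-1}(c_k)\in U_{sw}$ and $r_w^{-1}(d_k)\in U^{sw}$. On the other hand, $\tau_w(u)_k$ is the product of $c_k\in U_s$ and $d_k\,\omega r_w(a_{k+1})\in U^s$. So both $\tau_{sw}(u)_k$ and $\tau_s(\tau_w(u))_k$ are equal to
\[
r_s(d_k)\cdot\omega r_{sw}(a_{k+1})\cdot\omega r_s(c_{k+1}).\qedhere
\]
\end{proof}

So the $\tau_s$ satisfy the relations of $A$. These relations are invariant under reversal of words, hence $s\cdot f=f\circ\tau_s$ defines a left action, with $[w]\cdot f=f\circ\tau_{w^{-1}}$. By \eqref{eq4_1} we have $s\cdot\OO_k\subset\OO_k$.

For $f\in\OO_k$ and $\xi\in\n$, let $\partial_\xi f$ be the derivative at $c=0$ of $f(\exp(c\xi)u_k,u_{k+1},\dots)$. Let $\h_k(f)$ be the span of the root vectors $\xi\in\n$ such that $\partial_\xi f=0$. This is a graded subalgebra of $\n$ that contains all but finitely many of the root spaces of $\n$. The function $f$ is invariant under left multiplication of $u_k$ by the corresponding subgroup. In particular, $\h_k(f)=\n$ if and only if $f\in\OO_{k+1}$.

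For a graded subspace $\h$ of $\n$ we define a graded subspace
\[
\Theta_s\h=\n_s\oplus\{\xi\in\n^s\mid r_s(\UU(\n_s)\xi)\subset\h\},
\]
where the enveloping algebra $\UU(\n_s)$ acts by the adjoint action. This is a Lie algebra version of the action on closed sets of roots used by Krammer \cite{Kra} and Paris \cite{Par1}.

\begin{lem}\label{lem4_3}
For $f\in\OO_k$ we have $\h_k(s\cdot f)=\Theta_s\h_k(f)$.
\end{lem}

\begin{proof}
Write $u_j=a_jb_j$ with $a_j\in U_s$ and $b_j\in U^s$. Then
\[
(s\cdot f)(u)=f\big(r_s(b_k)a_{k+1},\,r_s(b_{k+1})a_{k+2},\dots\big).
\]
This does not depend on $a_k$, so $\n_s\subset\h_k(s\cdot f)$. Let $\xi\in\n^s$ be a root vector. Since $\exp(c\xi)a_kb_k=a_k\exp(c\,{\rm Ad}(a_k^{-1})\xi)\,b_k$, we have
\[
(\partial_\xi(s\cdot f))(u)=(\partial_\eta f)(\tau_s(u)),\qquad\text{where }\eta=r_s({\rm Ad}(a_k^{-1})\xi).
\]
The element $a_k$ and the sequence $(\tau_s(u)_j)_{j\ge k}$ can be prescribed independently. Moreover, $\eta$ is a polynomial in the coordinates of $a_k$. Its coefficients are, up to nonzero scalars, the root vectors $r_s\big(\prod_{i\in I_s}(\ad\,e_i)^{n_i}\xi\big)$. So $\partial_\xi(s\cdot f)=0$ if and only if all these root vectors lie in $\h_k(f)$.
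\end{proof}

For $k\in\Z$ we set $Y_k=\{g\in A\mid g\cdot f_0\in\OO_k\}$. Then $A^+Y_k\subset Y_k$, $Y_{k+1}\subset Y_k$, and the union of the $Y_k$ is $A$. For $g\in Y_k$, let $D_k(g)$ be the set of weights of the root vectors of $\n$ that do not lie in $\h_k(g\cdot f_0)$. It is finite, and it is empty if and only if $g\in Y_{k+1}$.

\begin{lem}\label{lem4_4}
The function $D_k$ satisfies {\rm(D1)}, {\rm(D2)}, {\rm(D3)} and {\rm(D4)}.
\end{lem}

\begin{proof}
Let $g\in Y_k$, $f=g\cdot f_0$ and $\h=\h_k(f)$. We use Lemma \ref{lem4_3} throughout.

{\it Condition (D1).} If a root vector $\xi$ of weight $\beta$ is not in $\Theta_s\h$, then some root vector of $r_s(\UU(\n_s)\xi)$ is not in $\h$. Its weight lies in $\beta+\R\alpha_s$.

{\it Condition (D2).} If $\xi\in\n\setminus\h$ is a root vector of weight $\beta\notin\R\alpha_s$, then $r_s^{-1}(\xi)$ lies in $\n^s$, has weight $s\beta$, and is not in $\Theta_s\h$.

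{\it Condition (D3).} Let $\n_s^-=\omega(\n_s)$, and let $\mathfrak s$ be the subalgebra generated by $\n_s$ and $\n_s^-$. Then $\n^s$ is an $\mathfrak s$-module, and $r_s$ preserves all its submodules. Let $\xi\in\n^s$ be a root vector that lies in $\Theta_s^2\h$. Then $\h$ contains
\[
r_s\big(\UU(\n_s)\,r_s(\UU(\n_s)\xi)\big)=r_s^2\big(\UU(\n_s^-)\,\UU(\n_s)\xi\big)=\UU(\mathfrak s)\xi,
\]
where the last equality comes from the Poincar\'e--Birkhoff--Witt theorem. This module contains $\xi$ and $r_s(\UU(\n_s)\xi)$. Hence
\[
\Theta_s^2\h\subset\Theta_s\h\qquad\text{and}\qquad\Theta_s^2\h\cap\n^s\subset\h.
\]
Each $\Theta_t$ preserves inclusions, so the first inclusion gives $D_k(xsg)\subset D_k(xs^2g)$. For $t\in T$, the operator $\Theta_t$ also preserves inclusions between the parts of two graded subspaces whose weights lie outside $V_T$. So the second inclusion gives $D_k(xg)\setminus V_T\subset D_k(xs^2g)$.

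{\it Condition (D4).} Let $w=w_T$. The algebra $\n^w$ is spanned by the root vectors of $\n$ whose weights lie outside $V_T$. So, if $D_k(g)\subset V_T$, then $f$ is invariant under left multiplication of $u_k$ by $U^w$. In \eqref{eq4_1} we have $r_w(b_k)\in U^w$. Thus $\Delta_T\cdot f=f\circ\tau_w$ does not depend on $u_k$.
\end{proof}

It remains to check (Y2). We use a test for divisibility of the kind found in Krammer \cite{Kra} and Brav--Thomas \cite{BrTh}. Fix $k$. We say that $s\in S$ is \emph{active} for $g\in Y_k$ if $\n_s\not\subset\h_k(g\cdot f_0)$, that is, if $D_k(g)$ meets $\R\alpha_s$. By Lemma \ref{lem4_3}, $s$ is never active for $sg$. Since the $\n_s$ generate $\n$, some $s$ is active for $g$ unless $g\in Y_{k+1}$.

\begin{lem}\label{lem4_5}
Let $s\ne t$, and let $w=\cdots st$ be the alternating product of $r$ letters ending with $t$, where $1\le r<m_{s,t}$. Write $\{s,t\}=\{s',t'\}$, where $s'$ is the first letter of this product. If $s$ is active for $g\in Y_k$, then $t'$ is active for $[w]g$.
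\end{lem}

\begin{proof}
Take $\beta\in D_k(g)\cap\R\alpha_s$. For each suffix $v$ of $w$ we have $\ell(vs)>\ell(v)$, hence $v\beta\in V^+$. So, when the letters of $w$ are applied to $\beta$ one at a time, no letter is applied to a multiple of its own simple root. By (D2) we get $w\beta\in D_k([w]g)$.

The root vectors of $\n$ with weight in $V_{\{s,t\}}$ lie in the subalgebra generated by $\n_s$ and $\n_t$. Since $w\beta\in V_{\{s,t\}}$, one of $s',t'$ is active for $[w]g$. It cannot be $s'$.
\end{proof}

\begin{lem}\label{lem4_6}
Let $g\in Y_k$, $x\in A^+$ and $s\in S$.
\begin{itemize}
\item[(1)] If $s$ is active for $g$ and $xg\in Y_{k+1}$, then $s$ right divides $x$.
\item[(2)] If all elements of $S$ are active for $g$ and $s$ does not left divide $x$, then $s$ is active for $xg$.
\end{itemize}
\end{lem}

\begin{proof}
Both parts are proved by induction on the length of $x$.

{\it Part (1):} We have $x\ne1$. Suppose that $s$ does not right divide $x$, and let $t\in S$ be a right divisor of $x$. Write $x=x'(\cdots st)$, where the alternating factor is as long as possible. Its length is less than $m_{s,t}$, since otherwise $s$ would right divide $x$. By Lemma \ref{lem4_5} the letter $t'$ is active for $(\cdots st)g$. By induction $t'$ right divides $x'$, which contradicts the maximality.

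{\it Part (2):} The case $x=1$ is clear. Otherwise let $t\in S$ be a left divisor of $x$, and write $x=(ts\cdots)x'$, where the alternating factor is as long as possible. Again its length is less than $m_{s,t}$. The element of $\{s,t\}$ that is not its last letter does not left divide $x'$, so by induction it is active for $x'g$. By Lemma \ref{lem4_5}, $s$ is active for $xg$.
\end{proof}

\begin{lem}\label{lem4_7}
Each $Y_k$ is saturated.
\end{lem}

\begin{proof}
Let $T$ be spherical and let $g,g'\in Y_k$ with $g'\in A_Tg$. By Theorem \ref{thm2_1}\,(2) we can write $g=xh$ and $g'=x'h$, where $h\in A$ and $x,x'\in A_T^+$ have no common right divisor in $S$. Suppose that $h\notin Y_k$. Then $h\in Y_j\setminus Y_{j+1}$ for some $j<k$, so some $s$ is active for $h\in Y_j$. Since $xh,x'h\in Y_{j+1}$, Lemma \ref{lem4_6}\,(1) shows that $s$ right divides both $x$ and $x'$. This is a contradiction.
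\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4_1}]
We have $1\in Y_0$, hence $A^+\subset Y_0$. Conversely, let $g\in Y_0$. A path from $1$ to $g$ lies in $Y_k$ for some $k\le0$. By Lemmas \ref{lem4_4} and \ref{lem4_7}, Theorem \ref{thm3_1} applies to each $Y_j$, with $Y_j'=Y_{j+1}$. Applying it for $j=k,\dots,-1$, we obtain a path from $1$ to $g$ in $Y_0$.

Suppose that this path leaves $A^+$. Then there exist $x\in A^+$ and $s\in S$ such that $s^{-1}x\in Y_0\setminus A^+$. Since $\partial_{e_i}f_0=1$ for all $i$, all elements of $S$ are active for $1\in Y_0$. By Lemma \ref{lem4_6}\,(2), $s$ is active for $x=s(s^{-1}x)$, which is impossible. So $Y_0=A^+$.

Finally, if $g$ acts trivially, then $g$ and $g^{-1}$ both lie in $A^+$, hence $g=1$.
\end{proof}

\section{Orders on pure Artin groups}\label{Sec5}

Let $\m$ be the ideal of $\OO$ generated by the variables, and let $\theta$ be the automorphism $x_{b,k}\mapsto x_{b,k+1}$. By \eqref{eq4_1}, the action of $A$ preserves $\m$ and commutes with $\theta$.

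Let $\LL$ be the group of automorphisms of $\m/\m^2$ of the form $x_{b,k}\mapsto x_{b,k+n_\gamma}$ for $b\in\g_\gamma$, where the $n_\gamma$ are integers indexed by the positive roots. It is a torsion-free abelian group. Let $\GG$ be the group of automorphisms of the algebra $\OO$ that preserve $\m$, commute with $\theta$, and induce an element of $\LL$ on $\m/\m^2$.

Theorem \ref{thm1_3} follows from the next two propositions. The second is in the spirit of Magnus' ordering of free groups and of Marin's argument \cite{Mar}.

\begin{prop}\label{prop5_1}
The group $PA$ embeds in $\GG$.
\end{prop}

\begin{proof}
Let $X={\rm Hom}(\Z^I,\{\pm1\})$. An element $\chi\in X$ acts on $\g_\gamma$ by $\chi(\gamma)$. So it acts on $U^\Z$, and on $\OO$ by $x_{b,k}\mapsto\chi(\gamma)x_{b,k}$ for $b\in\g_\gamma$. On $\g$ we have $\omega\chi=\chi\omega$ and $r_s\chi=(\chi\circ s)r_s$, hence $\tau_s\chi=(\chi\circ s)\tau_s$. Thus $A$ normalizes $X$ and acts on it through $W$. In particular $PA$ commutes with $X$.

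The space $\m/\m^2$ is the direct sum of copies $\g_\gamma^*[k]$ of the duals of the positive root spaces, for $k\in\Z$. We read the action of $s$ on it from \eqref{eq4_1}. If $\g_\gamma\subset\n_s$, then $s$ sends $\g_\gamma^*[k]$ identically to $\g_\gamma^*[k+1]$. Otherwise it sends $\g_\gamma^*[k]$ to $\g_{s\gamma}^*[k]$ by the transpose of $r_s$. So $s$ normalizes the group $X\times\LL$ of automorphisms of $\m/\m^2$.

By Theorem \ref{thm2_3}\,(3), $s^2$ acts on $\m/\m^2$ as an element of $X\times\LL$. Its component in $X$ is $\gamma\mapsto\prod_{i\in I_s}(-1)^{(\gamma,\varepsilon_i)}$, which takes the value $1$ on the roots of $\n_s$. Since $PA$ is generated by the conjugates of the $s^2$, each $g\in PA$ acts on $\m/\m^2$ as an element of $X\times\LL$. Let $\chi_g$ be its component in $X$.

As $PA$ commutes with $X$, the map $g\mapsto\chi_g^{-1}g$ is a homomorphism from $PA$ to $\GG$. If $g$ is in its kernel, then $g$ and $g^{-1}$ preserve $\OO_0$. By Theorem \ref{thm4_1} both lie in $A^+$, hence $g=1$.
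\end{proof}

\begin{prop}\label{prop5_2}
The group $\GG$ is bi-orderable.
\end{prop}

\begin{proof}
Let $\GG'$ be the kernel of $\GG\to\LL$. Since $\LL$ is bi-orderable, it suffices to find a positive cone on $\GG'$ invariant under conjugation by $\GG$.

Choose a well-order on $\mathcal B$. Order the variables $x_{b,k}$ lexicographically by $(b,k)$, and order the monomials of each degree lexicographically. These orders are preserved by $\LL$. We call a nonzero element of $\m^n/\m^{n+1}$ positive if its largest monomial has a positive coefficient. This makes $\m^n/\m^{n+1}$ an ordered abelian group, and $\LL$ preserves its order.

Let $g\in\GG'\setminus\{1\}$. Since $\bigcap_n\m^n=0$, there is a largest integer $n=n(g)\ge2$ such that $gx-x\in\m^n$ for all variables $x$. Let $\delta_g:\m/\m^2\to\m^n/\m^{n+1}$ be the nonzero linear map $x\mapsto gx-x$. It commutes with $\theta$, so there is a first $b\in\mathcal B$ such that $\delta_g(x_{b,0})\ne0$. We declare $g$ positive if this element is positive.

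The group $\GG'$ acts trivially on each $\m^n/\m^{n+1}$, so
\[
gg'x-x\equiv(gx-x)+(g'x-x)\pmod{\m^{n+1}}\qquad\text{if }n\le n(g),n(g').
\]
It follows that exactly one of $g,g^{-1}$ is positive, and that a product of positive elements is positive.

Let $h\in\GG$ induce $l\in\LL$. Then $n(hgh^{-1})=n(g)$ and $\delta_{hgh^{-1}}=l\delta_gl^{-1}$. So, for $b\in\g_\gamma$,
\[
\delta_{hgh^{-1}}(x_{b,0})=l\,\theta^{-n_\gamma}\,\delta_g(x_{b,0}),
\]
where $(n_\gamma)$ is the family that defines $l$. Both $l$ and $\theta$ preserve the order, hence $hgh^{-1}$ is positive whenever $g$ is.
\end{proof}

\section{Orders on Artin groups}\label{Sec6}

For each $i\in I$ take an oriented annulus with oriented core curve $c_i$. Plumb these annuli along disjoint squares, one for each edge of $\Gamma$, respecting the orientations of the annuli. We get a compact oriented surface $\Sigma$ in which $c_i$ and $c_j$ meet transversely once if $i$ and $j$ are adjacent, and are disjoint otherwise. The surface retracts onto the union of the $c_i$, so the classes $[c_i]$ are linearly independent in $H_1(\Sigma,\Z)$.

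The right-handed Dehn twists $t_i$ about the $c_i$ satisfy the relations of $\tilde A$ (see Perron--Vannier \cite{PeVa}). Composing with $\varphi$, we obtain a homomorphism $\mu:A\to\Mod(\Sigma)$. It need not be injective \cite{Waj}. What we need instead is the following.

\begin{prop}\label{prop6_1}
The kernel $N$ of $\mu$ is left-orderable.
\end{prop}

\begin{proof}
We have $t_i[c_j]=[c_j]-\kappa_{ij}[c_i]$, where $(\kappa_{ij})$ is the intersection matrix up to a global sign. This matrix is skew-symmetric, with $\kappa_{ij}=\pm1$ if $i$ and $j$ are adjacent, and $\kappa_{ij}=0$ otherwise. Let $\Lambda=\Z[z^{\pm1}]$. Set $b_{ii}=1+z$ and, for $i\ne j$,
\[
b_{ij}=\begin{cases}-1&\text{if }\kappa_{ij}=-1,\\-z&\text{if }\kappa_{ij}=1,\\0&\text{if }\kappa_{ij}=0.\end{cases}
\]
Let $M_i$ be the endomorphism of $\Lambda^I$ that sends the $j$-th basis vector $v_j$ to $b_{ij}v_i$. Then $M_i^2=(1+z)M_i$, and $1-M_i$ has determinant $-z$. If $i\ne j$ are not adjacent, then $M_iM_j=0$. If they are adjacent, then $M_iM_jM_i=zM_i$, hence
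\[
(1-M_i)(1-M_j)(1-M_i)=1-M_i-M_j+M_iM_j+M_jM_i,
\]
which is symmetric in $i$ and $j$. So $\sigma_i\mapsto1-M_i$ is a representation of $\tilde A$, a form of the Burau representation. Let $\psi:A\to{\rm GL}(\Lambda^I)$ be its composition with $\varphi$.

At $z=-1$ we have $b_{ij}=\kappa_{ij}$, so $\psi$ specializes to the action of $A$ on the span of the $[c_i]$. Hence $\psi(N)$ consists of matrices congruent to $1$ modulo $z+1$. Filter $\psi(N)$ by congruence modulo the powers of $z+1$. This is a chain of normal subgroups with trivial intersection, and each successive quotient embeds in the additive group of integer matrices. Thus $\psi(N)$ is left-orderable.

At $z=1$ the matrix $(b_{ij})$ is the Cartan matrix of $\Gamma$, so $\psi$ specializes to the action of $W$ on $\Z^I$. This action is faithful, because $\wt$ is equivariant and its image spans $V$. Hence $\ker\psi\subset PA$, and $\ker\psi$ is left-orderable by Theorem \ref{thm1_3}. So $N$ is an extension of $\psi(N)$ by the left-orderable group $N\cap\ker\psi$.
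\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1_2}]
The group $A$ acts on arcs through $\mu$. For $1\le j\le n$ choose $i\in I_{s_j}$, and let $a_j$ be an arc across the $i$-th annulus that meets $c_i$ once and misses the other core curves. Then $a_j$ is fixed by $s_l$ for all $l\ne j$, and $s_ja_j=t_i(a_j)$. The loop formed by $t_i(a_j)$ and $a_j$ has homology class $\pm[c_i]\ne0$, so $s_ja_j\ne a_j$. By Theorem \ref{thm2_4} we get $s_ja_j>a_j$. Again by Theorem \ref{thm2_4}, we can add arcs $a_{n+1},\dots,a_r$ so that only the identity of $\Mod(\Sigma)$ fixes all of $a_1,\dots,a_r$.

For $0\le j\le r$ let $G_j$ be the subgroup of the elements of $A$ that fix $a_1,\dots,a_j$. For $1\le j\le r$ set
\[
Q_j=\{g\in G_{j-1}\mid ga_j>a_j\}.
\]
These sets satisfy \eqref{eq2_1}, and $G_r=N$. By Proposition \ref{prop6_1} there is a positive cone $Q_{r+1}$ on $N$. So, for each $\epsilon\in\{\pm1\}^n$,
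\[
P^\epsilon=Q_1^{\epsilon_1}\sqcup\cdots\sqcup Q_n^{\epsilon_n}\sqcup Q_{n+1}\sqcup\cdots\sqcup Q_{r+1}
\]
is the positive cone of a left-order on $A$.

{\it Part (1):} For $j\le n$ we have $s_j\in Q_j$ and $\langle s_{j+1},\dots,s_n\rangle\subset G_j$. By \eqref{eq2_1}, all $s_j$-positive elements lie in $Q_j$.

{\it Part (2):} Take $\epsilon=(1,\dots,1)$, and let $g$ be a conjugate of some $s\in S$. Then $\mu(g)$ is a nontrivial mapping class and is a product of right-handed Dehn twists. So $g$ moves some $a_j$, and $ga_j\ge a_j$ for all $j$. Hence $g\in Q_j$, where $a_j$ is the first arc moved by $g$. Thus $g>1$.

It follows that $xy<xsy$ for all $x,y\in A$ and $s\in S$, since $(xy)^{-1}xsy=y^{-1}sy$. So, if a word over $S$ is a subword of another, the element that it represents is at most the element represented by the other. By Theorem \ref{thm2_5}\,(1) there is no infinite strictly decreasing sequence in $A^+$.
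\end{proof}

\end{document}
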